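# The minimal spanning tree of the configuration model with arbitrary degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimal spanning tree (MST) of the configuration model with i.i.d. edge weights. The degrees may be any numbers that are at least three, with no moment or regularity condition. We show that the MST is produced exactly by a line-breaking procedure. From this we derive explicit formulas for the order of the typical distance and of the diameter. We identify all subsequential limits of the rescaled distances, and give necessary and sufficient conditions for convergence as a measured metric space. Special cases are a stick-breaking construction of the scaling limit of the MST of the complete graph, and the length of optimal paths for every power-law exponent $\tau>1$.

---

A central reason for studying critical percolation on random networks is that critical clusters govern the geometry of the MST. Paths in the MST are the optimal paths of the strong-disorder regime. Braunstein et al. [10] predicted their length to be $n^{1/3}$ for degree exponent $\tau>4$ and $n^{(\tau-3)/(\tau-1)}$ for $\tau\in(3,4)$, and fitted $(\log n)^{\tau-1}$ to simulations for $\tau\in(2,3)$. Dhara [13] developed the critical theory of the configuration model in these three regimes, and listed the MST as an open problem.

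We solve this problem for general degree sequences, without passing through the critical window. One explicit function of the degrees turns out to control all distances in the MST. Before stating the results we introduce the model and two constructions.

## 1. Definitions and notation

Let $\mathrm{CM}_n(\boldsymbol d)$ be the configuration model with degrees $d_1\ge\dots\ge d_n$ and even total degree $\ell$. Each edge, including each parallel edge, receives an independent uniform weight. Let $\mathsf T_n$ be the MST of the largest component, with graph distance $\operatorname{dist}$ and the uniform probability measure. Let $U_1,U_2,\dots$ be independent uniform vertices of $[n]$.

**Assumption 1.** All $d_i\ge2$, and $\sum_{i:d_i\ge3}d_i\ge c_0\ell$ for a fixed $c_0>0$.

This holds whenever the minimum degree is at least three. It is in force throughout, except that Theorem 1 only needs $d_i\geq 2$. Constants $c,C$ depend only on $c_0$, and $\asymp$ means equality up to such constants. We write $X_n=\Theta_{\mathbb P}(a_n)$ if $X_n/a_n$ and $a_n/X_n$ are tight, and $(d)_j$ for the falling factorial. GP and GHP denote the Gromov–Prokhorov and Gromov–Hausdorff–Prokhorov topologies [14, 1].

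For $y\in(0,1]$ define
$$\varphi(y)=\sum_i d_i\,\mathbb P(\mathrm{Bin}(d_i-1,y)\ge1),\qquad \psi(y)=\sum_i d_i\,\mathbb P(\mathrm{Bin}(d_i-1,y)\ge2),$$
and put $r=\varphi/\psi$ and $k(y)=y\psi(y)$. The relevant scales are
$$y_*=\Big(\sum_i(d_i)_3\Big)^{-1/3},\qquad b=y_*^2\sum_i(d_i)_2,$$
$$D=r(y_*)+\int_{y_*}^1(r(y)-1)\frac{dy}y,\qquad H(M)=\int_{My_*}^1\ \max_{y\le z\le1}r(z)\,\frac{dy}y,\qquad H=H(1).$$

### 1.1 A discrete line-breaking construction

**Algorithm 1.**

- **(S0)** Give the half-edges i.i.d. uniform labels in $(0,1)$. Discard the smallest label at each vertex and list the other $T=\ell-n$ labels in increasing order. Let $v_t$ be the owner of the $t$-th. Position $t$ is *new* if $v_t\notin\{v_1,\dots,v_{t-1}\}$, and a *repeat* otherwise. Let $N_t$ count the new positions up to $t$, and let $t_1<t_2<\cdots$ be the repeats. The positions between $t_j$ and $t_{j+1}$ form *run* $j$. Here $t_0=0$, and the last run ends at $T$.
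- **(S1)** *Mark* each position $t$ of each even run independently with probability $1/(t+N_t-1)$.
- **(S2)** For each unmarked new position $t$, join $v_t$ to its *parent* $v_{t-1}$.
- **(S3)** For $j=1,2,\dots$, let $e_j$ be maximal such that all positions in $(t_{2j},e_j]$ are new and unmarked. Add the *link* $\{v_{t_{2j}-1},v_{e_j}\}$ if its endpoints are not yet connected.

The marks divide the runs into *pieces*. A piece is *marked* if its lowest position is marked. Position $t$ is *complete* if $t=T$, or $t+1$ is marked, or $t+1=t_j$ with $j$ odd.

### 1.2 The limiting trees

Let $\theta_1\ge\theta_2\ge\dots\ge0$ satisfy $\kappa:=1-\sum_i\theta_i^3\ge0$. Put
$$\psi_\theta(y)=\kappa y^2/2+\sum_i\theta_i\,\mathbb P(\mathrm{Poi}(\theta_iy)\ge2).$$
For $\theta_i>0$ let $\xi_{i,1}<\xi_{i,2}<\cdots$ be independent Poisson processes of rate $\theta_i$. Let $\Pi$ consist of the points $(\xi_{i,2},\xi_{i,j})$, $j\ge3$, together with an independent Poisson process on $\{0<x<y\}$ of intensity $\kappa x\,dx\,dy$. List $\Pi$ as $(x_j,y_j)_{j\ge1}$ with $y_j$ increasing. Then proceed as follows.

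1. Cut $(0,\infty)$ at the points $s_j=y_j^2/2$ into runs $(s_j,s_{j+1}]$, with $s_0=0$.
2. Cut the even runs further at Poisson marks of intensity $ds/(2s)$.
3. For $j\ge1$, glue the bottom of run $j$ to the point $x_j^2/2$.
4. For $j=1,2,\dots$, identify the top of run $2j-1$ with the top of the lowest piece of run $2j$, if they are not yet connected.

Stop this construction at the last mark or odd cut point below $y^2/2$. For large $y$, let $\mathcal T_\theta(y)$ be the component of $x_1^2/2$. Let $\mu_{\theta,y}$ be the normalized restriction to $\mathcal T_\theta(y)$ of $\kappa\,\mathrm{Leb}+\sum_i\theta_i\delta_{\xi_{i,2}^2/2}$.

Let $\mathcal M_\theta$ be the completion of $\bigcup_y\mathcal T_\theta(y)$. We will show that if $\int_1^\infty dy/\psi_\theta(y)<\infty$, then $\mu_{\theta,y}$ converges in probability to a probability measure $\mu_\theta$ on $\mathcal M_\theta$.

## 2. Main results

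### 2.1 Results for general degrees

**Theorem 1 (Exact construction).** *Algorithm 1 produces a forest with the law of the minimal spanning forest of $\mathrm{CM}_n(\boldsymbol d)$.*

**Theorem 2 (Typical distance and diameter).** *As $n\to\infty$,*
$$\operatorname{dist}(U_1,U_2)=\Theta_{\mathbb P}(D),\qquad \operatorname{diam}(\mathsf T_n)+\log\ell=\Theta_{\mathbb P}(H).$$
*If $\max_{[y_*,1]}r=o(D)$, then $\operatorname{dist}(U_1,U_2)/D\to2$ in probability.*

To describe all scaling limits, set
$$\Phi_{n,M}(\lambda)=\int_{My_*}^1\frac{\lambda r}{1+\lambda r}\,d\log\psi .$$

**Theorem 3 (All limits of distances).** *Suppose $D\to\infty$. Every subsequence has a further subsequence along which $b/D\to a\in[0,\infty)$, $d_iy_*\to\theta_i$ for each $i$, and*
$$\Phi(\lambda)=\lim_{M\to\infty}\lim_{n}\Phi_{n,M}(\lambda/D)$$
*exists for all $\lambda\geq0$. Along any such subsequence,*
$$\big(D^{-1}\operatorname{dist}(U_i,U_j)\big)_{i<j}\ \xrightarrow{d}\ \big(a\operatorname{dist}_{\mathcal M_\theta}(u_i,u_j)+Y_i+Y_j\big)_{i<j}.$$
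*Here the $u_i$ are i.i.d. samples from $\mu_\theta$. The $Y_i$ are i.i.d., independent of the rest, with $\mathbb Ee^{-\lambda Y_i}=e^{-\Phi(\lambda)}$. If $a>0$, then $\int_1^\infty dy/\psi_\theta<\infty$. If $a=0$, the first term is absent.*

**Theorem 4 (Convergence as a metric space).** *Suppose $b\to\infty$ and $d_iy_*\to\theta_i$ for each $i$.*

*(a) If*
$$\lim_{M\to\infty}\limsup_{n\to\infty}\ \frac1b\int_{My_*}^1(r(y)-1)\frac{dy}y=0,\tag{2.1}$$
*then $b^{-1}\mathsf T_n\xrightarrow{d}(\mathcal M_\theta,\mu_\theta)$ for GP. Otherwise $b^{-1}\mathsf T_n$ is not tight for GP.*

*(b) Suppose also $b/\log\ell\to\infty$. If $\lim_M\limsup_nH(M)/b=0$, then $\mathcal M_\theta$ is compact and the convergence holds for GHP. Otherwise $b^{-1}\mathsf T_n$ is not tight for GHP.*

**Remark 1.** Let $\mathcal M$ be the scaling limit of the MST of the complete graph [1]. For $d_i\equiv3$, Addario-Berry and Sen [4] proved that $n^{-1/3}\mathsf T_n\to6^{1/3}\mathcal M$ for GHP. In this case $b=(6n)^{1/3}$ and $\theta=0$, so Theorem 4 gives $\mathcal M_0\overset d=\mathcal M$. Section 1.2 is therefore a stick-breaking construction of $\mathcal M$, as asked for in [4].

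**Remark 2.** If $\sum_id_i^2=O(\ell)$, then $\mathrm{CM}_n(\boldsymbol d)$ is simple with probability bounded away from zero [16]. Theorem 2 then holds for the uniform simple graph with degrees $\boldsymbol d$.

### 2.2 Important examples

**Corollary 5 (Universal bound).** *Always $\operatorname{diam}(\mathsf T_n)=O_{\mathbb P}(n^{1/3}+\log\ell)$.*

**Corollary 6 (Power laws).** *Let $d_i=\lfloor3(n/i)^{1/(\tau-1)}\rfloor$, with $d_1$ adjusted for parity. The following hold, with $\sim$ understood in probability.*

| Exponent | Behavior of $\mathsf T_n$ |
|---|---|
| $\tau>4$ | $b^{-1}\mathsf T_n\to\mathcal M$ for GHP, with $b\asymp n^{1/3}$ |
| $\tau=4$ | $b^{-1}\mathsf T_n\to\mathcal M$ for GHP, with $b\asymp n^{1/3}(\log n)^{-2/3}$ |
| $3<\tau<4$ | $b^{-1}\mathsf T_n\to\mathcal M_\theta$ for GHP, with $\theta_i\propto i^{-1/(\tau-1)}$, $\kappa=0$, $b\asymp n^{(\tau-3)/(\tau-1)}$ |
| $\tau=3$ | $\operatorname{dist}(U_1,U_2)\sim\frac14(\log n)^2$ |
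| $2<\tau<3$ | $\operatorname{dist}(U_1,U_2)\sim\frac{2(\tau-2)}{(3-\tau)(\tau-1)}\log n$ |
| $\tau=2$ | $\operatorname{dist}(U_1,U_2)\sim2\log\log n$ |
| $1<\tau<2$ | $\operatorname{dist}(U_1,U_2)=\Theta_{\mathbb P}(1)$ |

*For $2<\tau\le3$ the diameter has the same order as the typical distance. Constants here may depend on $\tau$.*

Limits with random $Y_i$ also occur. Take one vertex of degree $\Delta$ with $n^{1/3}\ll\Delta\ll n$, and let all other degrees be three. Then $D\asymp\sqrt{n/\Delta}$, $a=0$, and $Y_1$ is non-degenerate.

## 3. Discussion

**Relation to previous work.** For the complete graph, the order $n^{1/3}$ was proved in [2] and the scaling limit in [1]. Broutin and Marckert [11] constructed that limit from convex minorants. The random 3-regular graph was treated in [4]. Bhamidi and Sen [7] obtained a Gromov–Hausdorff limit for rank-one random graphs with $\tau\in(3,4)$, leaving the mass measure open. We expect their limits to agree with $\mathcal M_\theta$, but do not prove this. Each of these works treats a single universality class.

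Corollary 6 confirms the exponents of [10] for $\tau>3$, except that the correction at $\tau=4$ is $(\log n)^{-2/3}$ and not $(\log n)^{-1}$. In the configuration model, the fit $(\log n)^{\tau-1}$ is correct at $\tau=3$ and fails for $\tau\in(2,3)$. In that range the single-edge constraint changes the critical behavior [13, 6], and we make no claim about simple graphs.

**Proof ideas.** We delete the heaviest edge of the 2-core repeatedly, as in the cycle-breaking of [1, 4]. We track the core with the labelled peeling process of Janson and Luczak [17]. The new observation is that this process, read backwards, is a line-breaking construction of the kind used for random trees in [8, 9, 12].

At label level $y$, the core has about $k(y)$ half-edges at branch points, and its unbranched paths have mean length about $r(y)$. An ancestral line visits different pieces independently, as in weighted recursive trees [18, 19]. It visits them at rate $d\log\psi$, which parallels the pond structure of invasion percolation on trees [3, 5, 15]. The diameter is bounded scale by scale, following the strategy of [2].

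Section 4 proves Theorem 1. Section 5 deduces the other results from four propositions, which are proved in Sections 6–9.

## 4. Proof of Theorem 1

Let $C$ be a weighted multigraph of minimum degree at least two. Let $e$ be its heaviest edge and $C'$ the 2-core of $C-e$. The minimal spanning forest of $C$ consists of that of $C'$, the edges of $C-e$ outside $C'$, and $e$ if and only if $e$ is a bridge of $C$. We iterate this from $C=\mathrm{CM}_n(\boldsymbol d)$, revealing the pairing only when needed.

At the start of a round the remaining half-edges are uniformly paired. The edge $e$ contains a uniformly chosen half-edge $h$, which we call *pending*. If the owner of $h$ has exactly one other unpaired half-edge, reveal the partner of that half-edge. Continue in this way as long as the vertex just reached is left with exactly one unpaired half-edge. This is the *first arm*.

If some revealed partner is $h$, then $e$ lies on a cycle component and the round ends. Otherwise the arm ends at a vertex that keeps at least two half-edges. We then reveal the partner of $h$ and peel a *second arm* in the same way. What remains is $C'$.

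Call an unpaired half-edge *available* unless it is pending or its partner is being revealed. Each choice above is uniform among the available half-edges, except that during a first arm $h$ is one further candidate. We realize the choices by taking the available half-edge of largest label, using an independent coin for $h$. This is legitimate because the available labels are exchangeable given the past.

A vertex with an available half-edge has at least two, so its smallest label is never chosen. The choices therefore run through the positions $T,T-1,\dots,1$. A vertex is peeled when its new position $t$ is chosen. At that moment the unpaired half-edges are those at the $t-1$ lower positions, $N_t$ discarded ones, and $h$ if it is still pending. Their number is even. Hence $h$ is pending exactly when $t$ lies in an even run, and it is then chosen with probability $1/(t+N_t-1)$. This is the mark. In its absence, $v_t$ is joined to $v_{t-1}$.

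Each repeat ends an arm. So a round consists either of a marked piece, or of the positions $t_{2j-1},\dots,e_j$. In the latter case $e$ is the $j$-th link. By induction from the bottom, it is a bridge exactly when (S3) adds it. ∎

Let $t(y)$ be the last complete position with label at most $y$. Let $C(y)$ be the core that remains when position $t(y)$ is reached. The proof shows that, given the rounds above $t(y)$, the graph $C(y)$ is a configuration model. Let $\mathcal T(y)$ be the tree of its minimal spanning forest that contains $v_{t_1}$.

Vertex $i$ has $d_i-2$ *slots*. They open at its new position, and each repeat of $i$ fills one. Let $\mu_y$ be the law of the owner of a uniform slot of $\mathcal T(y)$ that is free at $t(y)$. The *line* of a vertex consists of that vertex, its parent, its parent's parent, and so on. The line of a slot is that of its owner.

## 5. Proofs of the main results

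### 5.1 Elementary bounds

The functions $\varphi,\psi$ are nondecreasing, while $\varphi(y)/y$ and $\psi(y)/y^2$ are nonincreasing. Hence $2k(y)\le k(2y)\le8k(y)$, and $\log r$ is Lipschitz in $\log y$. Also $r\ge1$, $r(1)\le C$ and $y\varphi'=\varphi-\psi$. Integration by parts gives
$$\int_y^{y'}r\,d\log\psi=r(y)-r(y')+\int_y^{y'}(r(z)-1)\frac{dz}z.\tag{5.1}$$
Since $d_1y_*\le C$, we have $k(y_*)\asymp1$ and $r(y_*)\asymp b$. Moreover $\log(1/y_*)\asymp\log\ell$.

Next, $k(y)\ge c\sum_i(d_iy\wedge1)^3$, where the vertices of degree two are covered by $\psi(y)\ge c\ell y^2$. Hölder's inequality gives
$$\sum_i(d_iy\wedge1)^2\le Cn^{1/3}k(y)^{2/3},\qquad r(y)-1=\frac{y^2\varphi'(y)}{k(y)}\le C\Big(\frac n{k(y)}\Big)^{1/3}.\tag{5.2}$$

Below, $M$ is a large constant and $n\to\infty$ first. An event is *likely* if the limit superior of its failure probability is $O(M^{-c})$. We often use that $\int_y^1k^{-\gamma}\,d\log k\le C_\gamma k(y)^{-\gamma}$, and that $d\log k=dy/y+d\log\psi$.

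### 5.2 Key propositions

**Proposition 7 (Typical lines).** *Fix $L$. There are random variables $\Lambda_i\ge0$ and $W_i$, $i\le L$, with the following properties.*

*(i) Given the construction up to $t(My_*)$, the $W_i$ are i.i.d. with law $\mu_{My_*}$.*

*(ii) It is likely that the lines of the $U_i$ are disjoint until they enter $\mathcal T(My_*)$, and that they enter at the $W_i$ after $\Lambda_i+O_{\mathbb P}(1)$ steps.*

*(iii) For $\lambda_i\ge0$, the conditional expectation of $\exp(-\sum_i\lambda_i\Lambda_i)$, given the data in (i) and the $W_i$, is within $O(M^{-c})+o(1)$ of $\exp(-\sum_i\Phi_{n,M}(e^{\lambda_i}-1))$ in $L^1$. This holds uniformly in the $\lambda_i$.*

In particular, $\mathcal T(1)$ contains all but $o_{\mathbb P}(n)$ vertices, so it equals $\mathsf T_n$ with high probability.

**Proposition 8 (Heights).** *With probability at least $1-C/A-O(M^{-c})-o(1)$, every vertex of $\mathsf T_n$ is within distance $A\,(H(M^{1/5})+\log\ell)$ of $\mathcal T(My_*)$.*

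**Proposition 9 (Long lines).** *It is likely that $\mathsf T_n$ contains $\lfloor M^{1/400}\rfloor$ vertices at mutual distances at least $cH(M)-C\log\ell$.*

**Proposition 10 (The center).** *Suppose $b\to\infty$ and $d_iy_*\to\theta_i$ for each $i$.*

*(a) The spaces $(b^{-1}\mathcal T(My_*),\mu_{My_*})$ converge in law for GHP to $(\mathcal T_\theta(M),\mu_{\theta,M})$, jointly as nested spaces for finitely many $M$. Moreover $r(yy_*)/b\to y/\psi_\theta(y)$ locally uniformly.*

*(b) If $\int_1^\infty dy/\psi_\theta<\infty$, then $\mu_{\theta,M}$ converges in probability as $M\to\infty$.*

*(c) Under (2.1), the Prokhorov distance in $b^{-1}\mathsf T_n$ between $\mu_{My_*}$ and the uniform measure tends to zero in probability, as $n\to\infty$ and then $M\to\infty$.*

### 5.3 Completing the proofs

**Proof of Theorem 2.** Put $D_M=\int_{My_*}^1r\,d\log\psi$ and $r_M=\max_{[My_*,1]}r$. By (5.1),
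$$D=D_1+r(1),\qquad r_M\le D_M+C,\qquad D\le C_M(D_M+1).$$
The expected size of $\mathcal T(My_*)$ is at most $M^2b\le CM^2D$, and $\Phi_{n,M}(\lambda)\le\lambda D$. Proposition 7 therefore gives $\operatorname{dist}(U_1,U_2)=O_{\mathbb P}(D)$.

For the lower bound we may assume $D\to\infty$. We claim that
$$\Phi_{n,M}(\lambda)\ge\max\Big\{\frac{\lambda D_M}{1+\lambda r_M},\ \log\frac{1+\lambda r_M}{1+\lambda r(1)}\Big\}.\tag{5.3}$$
The first bound is immediate. For the second, let $r(z)=r_M$. Above $z$ we have $r\ge r_M\psi(z)/\psi$, and $\psi(1)/\psi(z)\ge r_M/r(1)$. Integrating gives the claim.

Now distinguish the cases $Ar_M/D\ge\sqrt A$ and $Ar_M/D<\sqrt A$. In both, (5.3) shows that $\liminf_n\Phi_{n,M}(A/D)\to\infty$ as $A\to\infty$. Proposition 7 then gives tightness of $D/\operatorname{dist}(U_1,U_2)$.

If $r_1=o(D)$, then $b=o(D)$ and $\Phi_{n,M}(\lambda/D)\to\lambda$. This yields the law of large numbers.

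The upper bound on the diameter follows from Proposition 8, since $b+\log\ell\le CH$. For the lower bound, note that $H\le H(M)+C_MD$. Apply Proposition 9 if $H(M)\ge H/2$, and the bound on typical distances otherwise. ∎

**Proof of Theorem 3.** The functions $\lambda\mapsto\Phi_{n,M}(\lambda/D)$ are Laplace exponents bounded by $\lambda$, and they decrease in $M$. A diagonal argument gives the subsequence, and $\Phi$ is a Laplace exponent. By Proposition 7, it is likely that
$$\operatorname{dist}(U_i,U_j)=\Lambda_i+\Lambda_j+\operatorname{dist}(W_i,W_j)+O_{\mathbb P}(1).$$
If $a=0$, the third term is $o_{\mathbb P}(D)$. If $a>0$, then $b\to\infty$, and Proposition 10(a) gives $\int_1^\infty dy/\psi_\theta\le1/a$. Parts (a) and (b) of that proposition then identify the limit of the third term. Use Proposition 7(iii), and let $n\to\infty$ and then $M\to\infty$. ∎

**Proof of Theorem 4.** (a) Condition (2.1) implies $\int_1^\infty dy/\psi_\theta<\infty$, so convergence follows from Proposition 10.

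Suppose (2.1) fails. Along a subsequence, $\liminf_nD_M/b$ is bounded below uniformly in $M$. If $D/b$ is unbounded there, typical distances are not tight by Theorem 2. Otherwise Theorem 3 applies along a further subsequence, and $\Phi\not\equiv0$ by (5.3). With positive probability, the first sampled point then has distance at least $Y_1>0$ from all others in the limit. This is impossible in a separable metric measure space.

(b) The condition on $H(M)$ implies (2.1). By Propositions 8 and 10(a), the Hausdorff distance between $\mathcal T_\theta(M)$ and $\mathcal T_\theta(M')$ is small in probability for large $M$, uniformly in $M'>M$. So $\mathcal M_\theta$ is compact. Propositions 8 and 10 now give GHP convergence. If the condition fails, Proposition 9 produces arbitrarily many points at mutual distance of order $b$ along a subsequence. ∎

**Proof of the corollaries.** By (5.2) and $k(y)\ge cy/y_*$, we have $H\le C(n^{1/3}+\log\ell)$. This is Corollary 5.

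For Corollary 6, note that $y_*\asymp n^{-1/3}$ for $\tau>4$, $y_*\asymp(n\log n)^{-1/3}$ for $\tau=4$, and $y_*\asymp n^{-1/(\tau-1)}$ for $\tau<4$. Comparing sums with integrals gives the following on $[y_*,1]$.

- For $\tau>4$, $\tau=4$ and $3<\tau<4$, $r(y)$ has order $1/y$, $1/(y\log(2/y))$ and $y^{3-\tau}$, respectively. Theorem 4(b) applies.
- For $\tau=3$, $2<\tau<3$ and $\tau=2$, $r(y)-1$ is asymptotic to $\log(1/y)$, $(\tau-2)/(3-\tau)$ and $1/\log(y/y_*)$, respectively, when $y_*\ll y\ll1$. Throughout, $r$ is $O(\log(2/y))$, $O(1)$ and $O(1)$, respectively. Theorem 2 applies.
- For $\tau<2$, $r(y)-1\le C(y/y_*)^{\tau-2}$, so $D=O(1)$. ∎

## 6. Key ingredients

### 6.1 Concentration of the core

Let $X_i(y)$ count the labels of $i$ that are at most $y$, and let $\eta_i$ be its second smallest label. Define
$$m=\sum_iX_i1_{\{X_i\ge2\}},\quad K=\sum_iX_i1_{\{X_i\ge3\}},\quad R=\sum_i(X_i-2)^+,\quad S=\sum_i(d_i-X_i)1_{\{X_i\ge2\}}.$$
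Thus $R(y)$ counts repeats and $S(y)$ counts free slots. The four means are $y\varphi$, $k$, $\int_0^y\psi$ and $(1-y)\psi$.

**Lemma 11.** *Put $\delta(y)=Ck(y)^{-1/10}$. The following event $\mathcal G$ is likely: for all $y\in[My_*/4,1]$, the deviations of $m,K,R,S$ from their means are at most $\delta y\varphi$, $\delta k$, $\delta k$, $\delta\psi$, respectively.*

*Proof.* Each of $m$, $K$, $R$ and $S+R=\sum_i(d_i-2)1_{\{X_i\ge2\}}$ is nondecreasing in $y$ and is a sum of independent terms. Treating $d_iy\le1$ and $d_iy>1$ separately, their variances are at most $Cy\varphi$, $Ck$, $Ck$ and $C\psi/y$.

Apply Chebyshev's inequality on a grid of relative mesh $k^{-1/10}$. Each grid point fails with probability $O(k^{-4/5})$, and a dyadic interval contains $O(k^{1/10})$ grid points. Sum over dyadic intervals and interpolate by monotonicity. ∎

On $\mathcal G$, the bound on $R$ shows that consecutive repeats near level $y$ are within $C\delta y$ of each other. In particular, a run spans a relative range $O(\delta)$, and $t(y)$ has label $(1-O(\delta))y$.

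### 6.2 Statistics of the pieces

Let $\rho_i\ge1$ be the number of consecutive new positions ending at that of $i$. Put $\bar y=1-\ell^{-1/100}$. If $\eta_i\le\bar y$, let $\pi_i$ be $d_i-2$ divided by the number of free slots at the top of the piece of $i$. Otherwise let $\pi_i=0$. For a piece $\sigma$ put $P_\sigma=\sum_{i\in\sigma}\pi_i$, and define
$$\mathcal E(y)=\sum_\sigma P_\sigma^2+\sum_{\sigma\text{ marked}}P_\sigma,$$
with both sums over the pieces above $t(y)$. Let $G_s$ be geometric on $\{1,2,\dots\}$ with mean $s$.

**Lemma 12.** *Let $I=(y,y']\subset[My_*/2,\bar y]$.*

*(a) For nondecreasing $f\ge0$,*
$$\mathbb E\Big[\sum_{\eta_i\in I}\pi_if(\rho_i);\mathcal G\Big]\le2\int_I\mathbb Ef(G_{2r})\,d\log\psi.$$

*(b) $\mathbb E[\mathcal E(y);\mathcal G]\le Ck(y)^{-9/10}$.*

*(c) For $f$ with values in $[0,1]$,*
$$\mathbb E\Big[\Big|\sum_{\eta_i\in I}\pi_if(\rho_i)-\int_I\mathbb Ef(G_r)\,d\log\psi\Big|;\mathcal G\Big]\le Ck(y)^{-1/20}.$$

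*Proof.* Put $a_i=(d_i-2)1_{\{\eta_i\le\bar y\}}/((1-\eta_i)\psi(\eta_i))$. For $z\le\bar y$ we have $1/(1-z)\le Ck(z)^{1/100}$. On $\mathcal G$, therefore, $\pi_i=a_i(1+O(k(\eta_i)^{-1/20}))$. Since $\eta_i$ has density $(d_i)_2z(1-z)^{d_i-2}$,
$$\sum_i\mathbb E[a_ig(\eta_i)]=\int_0^{\bar y}g\,d\log\psi,\qquad \sum_i\mathbb E[a_i^2;\eta_i>y]\le C\int_y^{\bar y}\frac{dz}{z(1-z)^2k(z)}\le Ck(y)^{-9/10}.\tag{6.1}$$
The first identity shows that it suffices to work with $a_i$.

Reveal the positions downwards. The next one is a repeat with conditional probability $K/m$. Discard all vertices reached after the first violation of the inequalities in $\mathcal G$. If that violation occurs during a run, complete each unfinished $\rho_i$ by coin tosses of success probability $1/r(\eta_i)$. This changes nothing on $\mathcal G$.

Given the past at level $\eta_i$, the variable $\rho_i$ is now a waiting time whose hazard is always $(1+O(\delta))/r(\eta_i)$. So it is dominated by $G_{2r(\eta_i)}$, and is within $O(\delta)$ of $G_{r(\eta_i)}$ in total variation. Part (a) follows from (6.1).

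At each later step of the run of $i$, the vertex $i'$ reached contributes an expected $a_{i'}$ of at most
$$C\sum_{i':X_{i'}=2}\frac2m\cdot\frac{d_{i'}-2}S\le\frac Cm.$$
The expected number of steps is at most $2r$, and $m\asymp rk$. So the vertices below $i$ in its run contribute $O(1/k(\eta_i))$ in expectation. With (6.1), this gives
$$\mathbb E\sum_{i,i'\text{ in the same run, above }y}a_ia_{i'}\le Ck(y)^{-9/10}.\tag{6.2}$$
Given the labels, the piece of $i$ is marked with probability at most $C\rho_i/m(\eta_i)$. This has conditional mean $O(1/k(\eta_i))$, and (b) follows.

For (c), let $\Delta_i$ be $f(\rho_i)$ minus its conditional mean at level $\eta_i$. If the run of $i$ ends before $i'$ is reached, then $\Delta_i$ is already determined and $\Delta_{i'}$ has conditional mean zero. Hence (6.2) bounds the second moment of $\sum a_i\Delta_i$. Replacing the conditional means by $\mathbb Ef(G_{r(\eta_i)})$ costs $O(\int_I\delta\,d\log\psi)$ in $L^1$. What remains is a sum of independent terms, whose mean and variance are controlled by (6.1). ∎

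By (b) and a union bound over dyadic levels, it is likely that
$$\mathcal E(y)\le k(y)^{-3/4}\quad\text{for all }y\ge My_*.\tag{6.3}$$

### 6.3 Independence along lines

Let $\mathcal D$ consist of the $\eta_i$, the labels of the repeats without their owners, and the marks. It determines the pieces, the complete positions, and all $\pi_i$ and $\rho_i$.

**Lemma 13.** *Condition on $\mathcal D$. Start $L$ lines below $\bar y$, either from distinct uniform free slots at a complete position, or from given vertices in distinct unmarked pieces. Follow them down to $t(y)$. They can be coupled with the following ideal process so that the two agree with probability at least $1-CL^2\sqrt{\mathcal E(y)}$.*

*(i) Independently for each line and each piece below its start, the line enters the piece at vertex $i$ with probability $\pi_i$, and then gains $\rho_i$ vertices.*

*(ii) The lines arrive at distinct uniform free slots at $t(y)$. Given the construction below $t(y)$, these slots are independent of (i), and that construction is itself independent of (i).*

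*On the event of agreement, the lines are disjoint above $t(y)$ and meet no mark there.*

*Proof.* The slots of $i$ carry i.i.d. uniform labels on $(\eta_i,1)$. Given $\mathcal D$, all assignments of repeats to slots opened earlier are therefore equally likely. The sets of eligible slots are nested, so the assignment can be generated upwards, with each repeat filling a uniform free slot. Hence, given the assignment below a position, the assignment above it is invariant under permutations of the slots free there.

Process the pieces downwards, recording for each started line the slot through which it leaves the processed part. By the invariance, these slots are uniform as long as they are distinct. At a piece $\sigma$, each line thus enters at $i$ with probability $\pi_i$. Two given lines both enter with probability at most $P_\sigma^2$.

A single line that enters an unmarked piece gains $\rho_i$ vertices. It leaves through the slot filled by the repeat below the piece, which differs from the slots of the other lines. So this step can be coupled with independent choices at cost $CL^2P_\sigma^2$. A marked piece, or a piece containing a starting vertex, is entered with probability at most $LP_\sigma$. Summing these costs proves the lemma. ∎

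### 6.4 Connectivity

**Lemma 14.** *Consider a configuration model with minimum degree at least two and total degree $m$. Suppose $K>0$ half-edges lie at vertices of degree at least three.*

*(a) These vertices lie in one component with probability $1-O(K^{-2/3})$.*

*(b) A given vertex of degree two lies in a cycle component with probability $1/(K+1)$.*

*(c) The expected number of cycle components of length $l$ is at most $(1-(K-1)/m)^l/l$.*

*Proof.* Suppressing the vertices of degree two leaves a uniform pairing of the $K$ half-edges. A set of total degree $s\le K/2$ is closed with probability
$$\binom{K/2}{s/2}\Big/\binom Ks\le\binom{K/2}{s/2}^{-1}.$$
There are at most $e^{Kh(s/K)/3}$ such sets, where $h$ is the binary entropy. Thus the probability of disconnection is at most $\sum_{4\le s\le K/2}C\sqrt s\,(s/K)^{s/6}$, which gives (a).

For (b), follow the path from one half-edge of the vertex. It is equally likely to end at the other half-edge of the vertex or at any of the $K$. Part (c) is a direct first moment. ∎

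Apply this to $C(y)$ on $\mathcal G$, with $k=k(y)$. With probability $1-O(k^{-c})$, the following holds.

$(\star)$ Every component of $C(y)$ other than that of $\mathcal T(y)$ is a cycle of length at most $Cr(y)\log k$. Together these cycles hold a fraction at most $k^{-3/4}$ of the free slots.

## 7. Typical lines: proof of Proposition 7

Fix $\varepsilon>0$ and let $k(y_\varepsilon)=\varepsilon n$. By (5.2), $\mathbb P(\eta_{U_i}\le y_\varepsilon)\le C\varepsilon^{2/3}$. Also $\mathbb P(\eta_{U_i}>\bar y)\to0$. By (5.1) and (5.2), both $r$ and $\int r\,d\log\psi$ are bounded by $C_\varepsilon$ on $[y_\varepsilon/2,1]$.

The proof of Lemma 12 then shows that $\rho_{U_i}=O_{\mathbb P}(1)$. Consequently, with high probability the $U_i$ lie in distinct unmarked pieces above $t(My_*)$. Apply Lemma 13, using (6.3).

Let $\Lambda_i$ be the gain of an ideal line that runs through all pieces from level $\bar y$ down to $t(My_*)$. It differs from the gain of the line of $U_i$ only through the pieces at or above that of $U_i$. By Lemma 12(a), this difference is $O_{\mathbb P}(1)$. By $(\star)$, the arrival slots can be replaced by i.i.d. samples from $\mu_{My_*}$ at cost $O(M^{-c})$. This proves (i) and (ii).

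Given $\mathcal D$, the $\Lambda_i$ are independent of each other and of the data in (iii). Each has Laplace transform
$$\prod_\sigma\Big(1-\sum_{i\in\sigma}\pi_i(1-e^{-\lambda\rho_i})\Big)=\exp\Big(-\sum_{\eta_i>My_*}\pi_i(1-e^{-\lambda\rho_i})+O\big(\sqrt{\mathcal E(My_*)}\big)\Big).$$
The error also covers the at most two pieces between $t(My_*)$ and level $My_*$.

With $\lambda'=e^\lambda-1$ we have $\mathbb E(1-e^{-\lambda G_r})=\lambda'r/(1+\lambda'r)$. Since $\int_{\bar y}^1d\log\psi\to0$, Lemma 12(c) gives (iii). ∎

## 8. Analysis of the diameter

### 8.1 Proof of Proposition 8

Let $z_0=My_*$. Define $z_j$ by $k(z_{j+1})=k(z_j)^{11/10}$, truncated at $1/2$. *Stage* $j$ consists of the positions in $(t(z_j),t(z_{j+1})]$. Put $k_j=k(z_j)$ and $r_j=\max_{[z_j/2,z_{j+1}]}r$. We work on $\mathcal G$ and (6.3). Each further estimate for stage $j$ fails with probability $O(k_j^{-c})$, and these probabilities sum to $O(M^{-c})$.

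**Lengths of lines.** The stage has $O(k_j^{11/10})$ runs, each dominated by $G_{2r_j}$. So all have length $O(r_j\log k_j)$. Take $\lambda=1/(8r_j)$ and put
$$Z_j=\sum_{i\text{ in stage }j}\pi_i(e^{\lambda\rho_i}-1).$$
Lemma 12(a) gives $\mathbb E[Z_j;\mathcal G]\le C\log k_j$.

The slot filled below a given unmarked piece is uniform. For a single line the product structure in Lemma 13 is exact, except that the line stops at a mark. So its gain within the stage has conditional $\lambda$-exponential moment at most $e^{Z_j}$. By a union bound over the pieces, every line has at most
$$h_j=Cr_j(Z_j+\log k_j)$$
vertices in the stage.

**Links.** Call a vertex of $C(z_{j+1})$ *good* if its line reaches $\mathcal T(z_j)$, or if it lies in $\mathcal T(z_j)$. Call it *bad* otherwise. By $(\star)$, the bad vertices form *bad trees*. Each consists of a cycle component of $C(z_j)$ minus an edge, or a marked piece of the stage, together with its descendants. Each has diameter $O(h_j)$.

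Let $W$ be the fraction of the free slots that belong to bad vertices, as the construction proceeds upwards. Suppose a repeat is followed by an unmarked piece with $s\geq0$ slots. The number of free slots changes by $s-1$. The number of bad ones changes by $s-1$ with probability $W$, and is otherwise unchanged. So this step preserves the conditional mean of $W$. A marked piece $\sigma$ increases $W$ by at most $P_\sigma$.

Given $\mathcal D$ and the earlier stages, $W$ is therefore a submartingale. By $(\star)$ and (6.3), its final mean is at most $2k_j^{-3/4}$. Doob's inequality gives $W\le k_j^{-2/3}$ throughout the stage.

A link has two bad endpoints only if both of its repeats fill bad slots. The probability that this happens anywhere in the stage, while $W\le k_j^{-2/3}$, is $O(k_j^{11/10-4/3})$. So we may assume that it does not happen.

Now let a bad tree lie in $\mathcal T(z_{j+1})$. The first link with an endpoint in it is a bridge, so it belongs to the forest, and its other endpoint is good. Hence every vertex of $\mathcal T(z_{j+1})$ is within $O(h_j)$ of $\mathcal T(z_j)$.

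To sum over stages, note that $\log k_j\le C(\log k_j-\log k_{j-1})$, where $k_{-1}=k_0^{10/11}$. Also $d\log k\le3\,dy/y$. Therefore
$$\mathbb E\Big[\sum_jh_j;\mathcal G\Big]\le C\sum_jr_j\log k_j\le CH(M^{1/5}).$$

**Positions above $t(1/2)$.** Here $K\ge cm\ge c\ell$. At each step of a line, the next vertex has at least three remaining labels with conditional probability at least $c$. Its $\eta$ is then below $1/4$ with probability at least $1/16$. So with high probability all lines have $O(\log\ell)$ vertices above $t(1/2)$.

The expected number of marks above $t(1/2)$ is $O(1)$. By Lemma 14(c), so is the expected number of cycle components of $C(1/2)$. This last stage thus has $O(1)$ bad trees in expectation, each of diameter $O(\log\ell)$. A path crosses each bad tree at most once. Markov's inequality completes the proof. ∎

### 8.2 Proof of Proposition 9

Fix a large constant $C_0$. For each integer $h$ with $C_0\le2^h\le\max_{[My_*,1]}r$, let $y_h$ be the last level at which $r=2^h$. Then
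$$H(M)\le C\log\ell+C\sum_h2^h\log k(y_h).$$
Group the $h$ according to $\lfloor\log_2\log k(y_h)\rfloor$. Keep the largest $h$ in each group, and keep only the even or only the odd groups. This retains a constant fraction of the sum. Order the retained levels increasingly, and write $k_1,k_2,\dots$ for their values of $k$. Then $k_i\ge k_{i-1}^2$, also for $i=1$ if we set $k_0=M^{1/4}$.

For a retained level $y_h$, define $y_h'$ by $\psi(y_h')=2\psi(y_h)$. It exists because $\psi(1)/\psi(y_h)\ge2^h/r(1)$. On the block $I=(y_h,y_h']$ we have $2^{h-1}\le r\le2^h$, so $\varphi$ at most doubles there. Since $d\log\varphi=(1-1/r)\,dy/y$, it follows that $y_h'\le4y_h$. The blocks are thus disjoint. As $r(y)\le C/y^2$, they lie below $1/4$ when $C_0$ is large.

On the $i$-th block, apply Lemma 12(c) with
$$f(\rho)=1\{\rho\ge2^h(\log k_i)/2000\}.$$
There $\mathbb Ef(G_r)\ge k_i^{-1/500}$, and the block has $d\log\psi$-measure $\log2$. So with probability $1-O(k_i^{-c})$, we have $\sum_{\eta_j\in I}\pi_jf(\rho_j)\ge ck_i^{-1/500}$. An ideal line then gains at least $2^h(\log k_i)/2000$ vertices in this block with probability at least $ck_i^{-1/500}$. Call this a *success*.

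Start $\lfloor k_i^{1/100}\rfloor$ lines from distinct uniform free slots at $t(2y_h')$, for the highest block. Lemma 13 applies with error $O(k_i^{1/50-3/8})$. With probability $1-O(k_i^{-c})$, at least $k_i^{1/200}\ge k_{i-1}^{1/100}$ lines succeed.

Keep $\lfloor k_{i-1}^{1/100}\rfloor$ of these. The selection depends only on the visits made so far, so their slots remain uniform. Follow them through the next block, and repeat.

After the lowest block, $\lfloor M^{1/400}\rfloor$ lines remain that have succeeded in every block. By Lemma 13 and $(\star)$, it is likely that they stay disjoint until they enter $\mathcal T(My_*)$. Their starting vertices are the required ones. ∎

## 9. The center: proof of Proposition 10

**(a)** The number of new positions below level $yy_*$ has mean $by^2/2+O(y^3)$ and variance at most its mean. The number of repeats below that level is tight. So level $yy_*$ corresponds to position $(1+o_{\mathbb P}(1))by^2/2$. After positions are divided by $b$, the marks converge to a Poisson process of intensity $ds/(2s)$ on the even runs.

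For fixed $i$, the labels of $i$ divided by $y_*$ converge to a Poisson process of rate $\theta_i$. For $i>J$ we have $d_iy_*\le CJ^{-1/3}$. On a bounded rescaled interval, the probability that any such vertex has four labels is therefore $O(J^{-1/3})$.

The rescaled second and third labels of a vertex $i>J$ have density $(d_i)_3y_*^3\,x\,(1+O(J^{-1/3}))$ on bounded subsets of $\{x<y\}$. These vertices form an independent array of rare events, and
$$\sum_{i>J}(d_i)_3y_*^3\to1-\sum_{i\le J}\theta_i^3.$$
Their contribution to the slot measure $y_*\sum_i(d_i-2)\delta_{\eta_i/y_*}$ has density $(1-\sum_{i\le J}\theta_i^3)\,x$ in mean, up to $O(J^{-1/3})+o(1)$. Its variance is $O(J^{-1/3})$.

Let $J\to\infty$. The pairs $(\eta_{v_{t_j}},\text{label of }t_j)/y_*$ converge to $\Pi$. Jointly, the rescaled slot measure converges to $\kappa x\,dx+\sum_i\theta_i\delta_{\xi_{i,2}}$.

In the limit, $\mathcal T_\theta(M)$ is assembled from finitely many pieces. Almost surely no attachment point or atom coincides with a cut point or a mark. The gluing pattern is therefore stable, and the piece lengths, attachment points and measures converge. This gives the joint GHP convergence.

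The same split of the vertices gives $y_*\psi(yy_*)\to\psi_\theta(y)$. Also $y_*\varphi(yy_*)=by+O(y^2)$, which yields the limit of $r$.

**(b) and (c)** Let $\nu$ be $\mu_{M'y_*}$ with $M'>M$ in case (b), and the uniform measure in case (c). Fix $\varepsilon>0$.

Since $\psi_\theta$ is increasing and $1/\psi_\theta$ is integrable, $y/\psi_\theta(y)\to0$. So by (5.1) and part (a), $b^{-1}\int r\,d\log\psi$ over $[M_0y_*,M'y_*]$ is small for large $M_0$, uniformly in $M'$. Under (2.1), the same holds over $[M_0y_*,1]$.

By Lemmas 12(a) and 13 and Proposition 7, we can thus fix $M_0$ with the following property. Outside an event of small probability, all but mass $\varepsilon$ of both $\nu$ and $\mu_{My_*}$ sits on vertices whose lines enter $\mathcal T(M_0y_*)$ within $\varepsilon b$ steps. This holds uniformly in $M>M_0$.

Partition $\mathcal T(M_0y_*)$ into a tight number of cells of diameter at most $\varepsilon b$. For a cell, let $X$ and $x$ be the masses under $\nu$ and $\mu_{My_*}$ of the vertices whose lines enter through it.

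Condition on the construction below $t(My_*)$, which determines $x$. By Lemma 13 and $(\star)$, two independent samples from $\nu$ enter $\mathcal T(My_*)$ as two independent samples from $\mu_{My_*}$, up to an expected error $O(M^{-c})+o(1)$. Hence the conditional means of $X$ and $X^2$ are close to $x$ and $x^2$, and
$$\mathbb E(X-x)^2=O(M^{-c})+o(1).$$
For large $M$, the Prokhorov distance between $\nu$ and $\mu_{My_*}$ in $b^{-1}\mathsf T_n$ is therefore $O(\varepsilon)$, outside an event of small probability. This proves (c).

In case (b), let $n\to\infty$ using part (a). It follows that $(\mu_{\theta,M})_M$ is Cauchy in probability on the complete space $\mathcal M_\theta$. Every $\theta$ is covered by this argument. Indeed, take degrees $\lfloor A\theta_i\rfloor$ for the positive $\theta_i$ with $i\le J$, add about $(1-\sum_{i\le J}\theta_i^3)A^3/6+A^{5/2}$ vertices of degree three, and let $A\to\infty$ with $J\to\infty$ slowly. ∎

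## 10. Conclusion

We have shown that the MST of the configuration model has an exact line-breaking description. Its distances are governed by the single function $r$, for every degree sequence satisfying Assumption 1.

Three questions remain. Vertices of degree one add pendant trees to the 2-core, and we have not analyzed them. For uniform simple graphs with bounded second moment we transferred Theorem 2, but not the distributional limits. Finally, when the second moment diverges, conditioning on simplicity destroys the exchangeability of slots, and our method does not apply.
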